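\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\OP}[1]{\operatorname{#1}}
\newcommand{\GL}{\OP{GL}}
\newcommand{\SL}{\OP{SL}}
\newcommand{\Gal}{\OP{Gal}}
\newcommand{\WD}{\OP{WD}}
\newcommand{\AI}{\OP{AI}}
\newcommand{\Ind}{\OP{Ind}}
\newcommand{\ad}{\OP{ad}}
\newcommand{\tr}{\OP{tr}}
\newcommand{\Res}{\OP{Res}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title[Galois representations and monodromy]{Galois representations attached to automorphic forms on $\GL_2$ over quadratic extensions of totally real fields}
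\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Mok's theorem on the Galois representations attached to cusp forms of cohomological type on $\GL_2$ from CM fields to all quadratic extensions of totally real fields, without any descent condition on the central character. For a set of primes $p$ of density one we prove full local-global compatibility away from $p$, including the monodromy operator.
\end{abstract}

\maketitle

\section{Introduction}

Building on \cite{HST,T,BH}, Mok \cite{M1} attached two-dimensional $p$-adic Galois representations to cuspidal automorphic representations of cohomological type on $\GL_2$ over a CM field, under a condition on the central character. He proved local-global compatibility away from $p$ up to semi-simplification.

Over CM fields much more is now known. The representations exist for $\GL_n$ with no condition on the central character \cite{HLTT,Scho}. Compatibility up to semi-simplification holds away from $p$ \cite{V} and at $p$ \cite{AHTW}. For $\GL_2$ the monodromy operator was determined by Allen--Newton \cite{AN} in weight zero for a density one set of $p$, and by Matsumoto \cite{Ma} in any weight for a set of positive density.

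This later work depends on the fact that $\GL_n$ over a CM field is a Levi subgroup of a group with a Shimura variety, and it does not apply to a field such as $\Q(\sqrt[4]{2})$. For a general quadratic extension of a totally real field, the closest earlier result is \cite[Theorem 2.7.3]{BCGP}. There Boxer, Calegari, Gee and Pilloni carry over Mok's construction in weight zero with trivial central character, again up to semi-simplification. Our purpose is to determine the monodromy operator over such fields.

Let $F$ be totally real, and let $K/F$ be a quadratic extension of any signature, with conjugation $\tau$. Let $\pi$ be a cuspidal automorphic representation of $\GL_2(\A_K)$. We say that $\pi$ is of \emph{cohomological type} if $\pi=\pi_0\otimes|\det|^s$, where the parameter of $\pi_0$ at each place above a real place $v$ of $F$ restricts to $\C^\times$ as
\[
(z/\bar z)^{\nu_v/2}\oplus(z/\bar z)^{-\nu_v/2},
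\qquad \nu_v\in\Z_{\geq1},\quad 2s\in\nu_v+1+2\Z .
\]
For $K$ a CM field this is the definition in \cite{M1}. If $K$ is neither CM nor totally real, every regular algebraic cuspidal representation is of this type, by the purity lemma of \cite{Cl} applied to its $\OP{Aut}(\C)$-conjugates.

\begin{theorem}\label{main}
Let $\pi$ be of cohomological type.
\begin{enumerate}
\item For each prime $p$ and each $\iota_p:\overline{\Q}_p\cong\C$ there is a continuous irreducible representation $\rho_p:G_K\to\GL_2(\overline{\Q}_p)$ such that, for every finite place $w\nmid p$,
\[
\iota_p\WD(\rho_p|_{G_{K_w}})^{ss}\cong\mathcal L_w(\pi_w\otimes|\det|^{-1/2})^{ss}.
\]
\item For all $p$ in a set of Dirichlet density one, all $\iota_p$, and every finite place $w\nmid p$,
\[
\iota_p\WD(\rho_p|_{G_{K_w}})^{F\text{-}ss}\cong\mathcal L_w(\pi_w\otimes|\det|^{-1/2}).
\]
\end{enumerate}
\end{theorem}

Part (1) is an adaptation of \cite{M1}, and the main content is part (2). It concerns the places where $\pi_w$ is \emph{special}, that is, a twist of the Steinberg representation. There we show that the monodromy is nonzero even modulo $p$.

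\begin{theorem}\label{residual}
Suppose that $\pi_w$ is special. For all $p$ in a set of Dirichlet density one and all $\iota_p$, the image of the inertia group at $w$ under $\bar\rho_p$ has order divisible by $p$.
\end{theorem}

\begin{rem}
Part (2) is expected to hold for every $p$, and we fall short of this. Our argument works modulo $p$. It needs $p$ to be large, to split in an auxiliary imaginary quadratic field, and to give a large residual image (see theorem \ref{precise}). We make no assertion at places above $p$.
\end{rem}

\subsection*{About the proof}
The arguments of \cite{AN,Ma} use potential automorphy. They need Galois representations for torsion classes over the base field, which we do not have over $K$. We compare instead a multiplicity one statement with the singularities of a local lifting ring.

We tensor $\pi$ with a monomial representation of large dimension $m$, as in Harris's tensor product trick \cite{Ha}. We then lift the result to the unitary group $U(n,n)$ over $F$, where $n=2m$. The lift contributes to coherent cohomology, and in the highest degree it does so with multiplicity one. We apply the Taylor--Wiles method in the form of Calegari--Geraghty \cite{CG}. Multiplicity one bounds the embedding dimension minus the dimension of the patched Hecke algebra by a linear function of $m$. If the monodromy were zero, a local computation would make this difference quadratic in $m$. A related passage from patched modules to tangent spaces occurs in \cite{AC1}.

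For this comparison the patched Hecke algebra has to fill out a whole component of a product of local lifting rings. Since the weight on $U(n,n)$ is irregular, the usual dimension count does not give this. We repair it in three steps.
\begin{itemize}
\item The lift is invariant under a quadratic twist. By multiplicity one, all of its automorphic deformations are induced from $K$.
\item The twist acts with opposite signs on adjacent limits of discrete series at the real places split in $K$, as in Labesse--Langlands \cite{LL}. These places therefore impose no relations.
\item At $p$ we need only a bound on dimension. It follows from the congruences of Boxer \cite{Bo} and Goldring--Koskivirta \cite{GK}, together with the dimension of the Emerton--Gee stack \cite{EG}.
\end{itemize}

\subsection*{On the use of endoscopic classification}
Through \cite{M1} we use Arthur's classification for $\OP{GSp}_4$. We also use the classification for quasi-split unitary groups \cite{M2} and the stabilization of the twisted trace formula \cite{MW}. Our theorems depend on the twisted weighted fundamental lemma to the same extent as these references.

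\subsection*{Organization of the paper}
Section 2 collects the results that we quote. Section 3 constructs $\rho_p$. Section 4 defines the lift to $U(n,n)$ and computes the action of the quadratic twist. Section 5 carries out the Taylor--Wiles construction, and section 6 proves the main theorems.

\begin{notation}
We write $G_L$ for an absolute Galois group, $W_L$ for a Weil group, and $q_v$ for the cardinality of the residue field at $v$. The local Langlands correspondence is $\mathcal L_w$, and $\AI$ is automorphic induction \cite{AC}. A bar denotes semi-simplified reduction. The field $K$ has $r_1$ real and $r_2$ complex places.
\end{notation}

\section{Resume on unitary groups and lifting rings}

\subsection{Automorphic representations}
Let $k\subset\C$ be imaginary quadratic and put $E=Fk$. Assume that $E/F$ is unramified at all finite places. Let $G=U(n,n)$ be the quasi-split unitary group for $E/F$. At a place $v$ split in $E$ we choose a place above $v$ and identify $G(F_v)$ with $\GL_{2n}(F_v)$. Archimedean parameters are written using the embeddings that extend $k\subset\C$.

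Let $\Pi$ be a cuspidal representation of $\GL_{2n}(\A_E)$ that is conjugate symplectic, meaning that $L(s,\Pi,\OP{As}^-)$ has a pole at $s=1$. Suppose that its parameter at each $v\mid\infty$ is
\begin{equation}\label{arch}
\bigoplus_{i=1}^n\big((z/\bar z)^{a_{v,i}}\big)^{\oplus2},
\qquad a_{v,1},\dots,a_{v,n}\in\tfrac12+\Z\ \text{ distinct}.
\end{equation}

\noindent(A1) The automorphic forms on $G$ with the Hecke eigenvalues of $\Pi$ at almost all places are cuspidal. They form the multiplicity free sum of all members of the global packet of $\Pi$. At a split place the local packet is $\{\Pi_v\}$, and at an unramified place it has exactly one spherical line \cite[section 2.5]{M2}.

\smallskip\noindent(A2) The packet at $v\mid\infty$ consists of $2^n$ non-degenerate limits of discrete series $\pi_{v,I}$, indexed by $I\subset\{1,\dots,n\}$. Adding $i$ to $I$ reflects the Weyl chamber in the noncompact root $\alpha_i$ that joins the two copies of $a_{v,i}$. For a suitable labelling there are an automorphic vector bundle $\cE$ and an integer $t$ with the following property. The relative Lie algebra cohomology of $\bigotimes_v\pi_{v,I_v}$ with coefficients corresponding to $\cE$ is one-dimensional, and lies in degree $t-\sum_v|I_v|$ \cite[Theorem 3.2.1]{BHR}.

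\subsection{Coherent cohomology}
Let $U\subset G(\A_F^\infty)$ be neat, and hyperspecial at the places not split in $E$. The locally symmetric variety of level $U$ is a union of components of a PEL Shimura variety. Let $X_U$ be a smooth projective toroidal compactification over a ring of integers in which the bad primes are inverted \cite{La1}. Write $\cE_a$ for the subcanonical extension of $\cE$ tensored with the $a$-th power of the Hodge line bundle $\omega_X$.

\smallskip\noindent(S1) The groups $H^i(X_U,\cE_a)$ do not depend on the cone decomposition. Over $\C$ they are computed by automorphic forms, by \cite{Su} and Serre duality. At a good prime $p$ the prime-to-$p$ Hecke operators act on them integrally.

\smallskip\noindent(S2) For $a$ large, $\cE_a$ has no higher cohomology modulo $p$. This follows from the relative vanishing theorem of \cite{La2} and the ampleness of $\omega_X$ on the minimal compactification.

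\smallskip\noindent(S3) Modulo a good prime there is a chain $X_U=Z_0\supset Z_1\supset\dots\supset Z_b=\emptyset$, where $Z_{i+1}$ is cut out by a section of $\omega_X^{b_i}|_{Z_i}$ that is not a zero divisor, and $b_i>0$. These Hasse invariants are compatible with change of prime-to-$p$ level and with prime-to-$p$ Hecke operators \cite{Bo,GK}.

\smallskip\noindent(S4) For $a$ large, the eigenforms in $H^0(X_U,\cE_a)$ in characteristic zero are cusp forms of regular weight. Each has a representation $R:G_E\to\GL_{2n}(\overline\Q_p)$ with $R^c\cong R^\vee(1-2n)$, where $c$ is complex conjugation. It satisfies local-global compatibility at split places away from $p$. If $p$ is good, $R$ is crystalline above $p$, with regular Hodge--Tate weights depending only on $\cE$ and $a$. See \cite{M2} and \cite[Theorem 2.1.1]{BLGGT}.

\subsection{Lifting rings}
Let $p$ be odd and let $\FF$ be a finite field of characteristic $p$. \emph{All lifting rings and deformation rings below are taken in characteristic $p$, as $\FF$-algebras.} For a local field of residue characteristic different from $p$, the lifting ring of an $n$-dimensional representation has dimension $n^2$ \cite[Theorem 2.5]{Sho}.

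\begin{lemma}\label{alg}
Let $L/\Q_p$ be finite and let $\bar r:G_L\to\GL_n(\FF)$. The lifting ring of $\bar r$ has a quotient $R^{\rm alg}$, of dimension at most $n^2+[L:\Q_p]n(n-1)/2$, with the following property. Let $r$ be a lifting to a reduced complete Noetherian local $\FF$-algebra $A$. Suppose that some direct sum $r\oplus r'$ factors through the special fibre of a crystalline lifting ring with fixed Hodge--Tate weights. Then $r$ factors through $R^{\rm alg}$.
\end{lemma}

\begin{proof}
Let $\mathcal X_n$ be the stack of rank $n$ \'etale $(\varphi,\Gamma)$-modules. Its reduced substack $\mathcal X_{n,\rm red}$ is algebraic of dimension $[L:\Q_p]n(n-1)/2$ \cite[Theorem 6.5.1]{EG}. The lifting ring is versal for $\mathcal X_n$ modulo $p$, with $n^2$ framing variables \cite[section 3.6]{EG}. Let $R^{\rm alg}$ be the quotient cut out by $\mathcal X_{n,\rm red}$. It satisfies the dimension bound.

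The special fibre of a crystalline stack is algebraic of finite type, and the special fibres of the crystalline lifting rings are versal rings for it \cite[section 4.8]{EG}. Formal objects of an algebraic stack over $A$, and their automorphisms, are effective. Hence $r\oplus r'$ and its automorphism $(1,-1)$ come from a $(\varphi,\Gamma)$-module with an involution over $\OP{Spec}A$. The $+1$-eigenspace gives a morphism $\OP{Spec}A\to\mathcal X_n$ that induces $r$. It factors through $\mathcal X_{n,\rm red}$ because $A$ is reduced.
\end{proof}

\section{Galois representations attached to cusp forms on $\GL_2(\A_K)$}

\subsection{Proof of theorem \ref{main}(1)}
We suppress $\iota_p$ and put $\phi_w(\pi)=\mathcal L_w(\pi_w\otimes|\det|^{-1/2})^{ss}$. If $\pi$ is dihedral, we induce the corresponding Galois character. Assume that it is not. Its adjoint lift is then cuspidal and stays so under quadratic base change, so $\pi$ stays cuspidal in any tower of quadratic extensions.

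Let $\omega$ be the central character of $\pi_0$. It has finite order, and has sign $(-1)^{2s}$ at real places. Let $\omega_0$ be the $2s$-th power of the character of $\Q(\sqrt{-1})/\Q$, composed with the norm from $K$.

\smallskip\emph{Step 1.} Suppose that $\omega=\omega_0$. For each quadratic character $\eta$ of $G_K$ there is a semi-simple $R_\eta:G_F\to\GL_4(\overline\Q_p)$ that matches $\AI(\pi\otimes\eta)\otimes|\det|^{-1/2}$ up to semi-simplification at all places not above $p$.

Indeed, if the induction is not cuspidal, it is a sum of Hilbert modular forms. Otherwise it is of symplectic type by the factorization in \cite[Proposition 5.1]{M1}, which holds for any quadratic extension. At every real place of $F$, split in $K$ or not, its parameter is twice a discrete series parameter of $\GL_2(\mathbf R)$. So it comes from a form on $\OP{GSp}_4$ in the holomorphic limit of discrete series, and \cite[Theorem 4.14]{M1} supplies $R_\eta$.

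The characters $\delta=\eta\eta^\tau$ form an infinite group. Put $V_\delta=R_\eta|_{G_K}\otimes\eta$. At a place $w\nmid p$ split over $F$ we have
\begin{equation}\label{twist}
(V_\delta|_{W_{K_w}})^{ss}=\phi_w(\pi)+\delta\,\phi_w(\pi^\tau).
\end{equation}
By Cebotarev density, the following holds in the Grothendieck group of $G_K$:
\[
V_\delta+\delta V_{\delta'}-\delta V_1=V_{\delta'}+\delta'(V_\delta-V_1).
\]
Let $\delta'$ run along a non-principal ultrafilter, and take the limit of the multiplicity of each irreducible representation. Then $V_{\delta'}$ tends to a true representation $\rho$. The last term tends to zero, since an irreducible representation has finitely many self-twists. So $V_\delta=\rho+\delta(V_1-\rho)$.

Compare this with \eqref{twist} for $\delta=1$, and for a $\delta$ that is unramified and non-trivial at $w$. We obtain
\begin{equation}\label{odd}
\tr\rho(g)=\tr\phi_w(\pi)(g)
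\end{equation}
whenever $w\nmid p$ splits over $F$ and $g\in W_{K_w}$ has odd valuation. By twisting, a representation satisfying \eqref{odd} also exists whenever $\omega/\omega_0$ is the square of a finite order character.

\smallskip\emph{Step 2.} In general the obstruction to such a square root lies in $H^2(K,\pm1)\subset\OP{Br}(K)$, and it vanishes at the archimedean places. It is killed by $K(\sqrt d)$ for every totally positive $d\in F$ that is a non-square at finitely many given places of $K$. Outside a fixed finite set, each place of $K$ splits in infinitely many of these fields.

The representations given by step 1 over the fields $K(\sqrt d)$ are Galois invariant and agree on composita, by Cebotarev density. The patching lemma \cite{So} gives a semi-simple $\rho_p$ over $K$ with the correct Frobenius trace at almost all places split over $F$. This property characterizes $\rho_p$, so its formation commutes with base change.

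\smallskip\emph{Step 3.} Let $w\nmid p$ be arbitrary, and let $g\in W_{K_w}$ have nonzero valuation. We make a succession of totally real quadratic extensions of $F$, keeping $g$ in the Weil group of a place above $w$. First we make $w$ split over $F$ without changing $K_w$. Then we make extensions unramified at $w$ until $g$ has odd valuation. Finally we kill the obstruction of step 2. This is possible because some non-trivial quadratic character of the Weil group is trivial on $g$.

Thus \eqref{odd} holds for all $g$ of nonzero valuation. For $g$ in inertia and $h$ a Frobenius lift, the traces of $gh^j$ ($j\in\Z$) satisfy a linear recurrence, so it holds for $g$ as well. This proves compatibility up to semi-simplification, and shows that $\dim\rho_p=2$.

If $\rho_p$ were reducible, its constituents would come from Hecke characters by \cite{He}, since the Hecke eigenvalues lie in a number field. This contradicts the cuspidality of $\pi$. \qed

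\subsection{The image}

\begin{lemma}\label{big}
If $\pi$ has a special component, then for all $p$ in a set of density one and all $\iota_p$, the image of $\bar\rho_p$ contains a conjugate of $\SL_2(\FF_p)$.
\end{lemma}

\begin{proof}
Let $\pi_w$ be special and $w\nmid p$. The eigenvalues of a Frobenius lift at $w$ have ratio $q_w$, so the projective image of $\rho_p$ is infinite. Also $\pi$, and hence $\rho_p$, has no self-twist. So the projective image is Zariski dense in $\OP{PGL}_2$.

Since these two eigenvalues are distinct, the $\rho_p$ are defined over the completions of a single number field. Apply \cite[Theorem 3.17]{Lar} to their restrictions of scalars to $\Q_p$. For a density one set of $p$, the Galois image gives a hyperspecial subgroup of the simply connected cover of the adjoint monodromy group. That cover is then a product of Weil restrictions of $\SL_2$ from unramified extensions. Taking commutators, the image of each $\rho_p$ contains a conjugate of $\SL_2(\Z_p)$.
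\end{proof}

\section{Lifting to $U(n,n)$}

\subsection{The lift}
Fix a place $w_0$ at which $\pi$ is special, and let $\ell$ be its residue characteristic. Fix an imaginary quadratic field $k\not\subset K$ in which $\ell$ is inert. Put $E=Fk$ and $M=Kk$. The group $\Gal(M/F)$ is generated by $\tau$, which fixes $E$, and $c$, which fixes $K$. Let $K'$ be the fixed field of $\tau c$.

We will replace $F$ by solvable totally real extensions that are linearly disjoint from a given field and have finitely many prescribed completions \cite[Lemma 4.1.2]{CHT}. After a first such replacement we may assume that the place $v_0$ of $F$ below $w_0$ splits completely in $M$, and that $\pi$ has Iwahori fixed vectors above $v_0$. Now fix an odd prime $m>2r_2$ and put $n=2m$.

Choose a cyclic extension $M_0/\Q$ of degree $m$, not contained in $M$, in which $\ell$ splits completely. Choose an automorphic character $\xi_0$ of the norm one torus of $M_0k/M_0$ that is trivial at the places above $\ell$, and whose archimedean weights are $m$ integers with differences greater than $\max_v\nu_v$. This is possible because the torus is compact at all these places. Put $\xi(z)=\xi_0(z/\bar z)$. We use the same letter for the composite of a character with a norm.

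Next we choose a character $\psi$ of $\A_M^\times/M^\times$ extending $\omega^{-1}$. Let $\mu$ be a Hecke character of $k$ that extends the character of $k/\Q$, with $\mu_\infty(z)=z/|z|$. The character $\omega^{-1}\mu^{-2s}|_{\A_K^\times}$ has finite order and is trivial at infinity, so it has an extension of finite order to $M$. Multiplying this extension by $\mu^{2s}$ gives a first choice of $\psi$.

We may multiply $\psi$ by $\theta/\theta^c$, where $\theta$ has finite order and finitely many prescribed local components. For a place of $F$ split completely in $M$, we identify the two places of $K$ above it with the two places of $M$ above the chosen place of $E$. We can then arrange the following.
\begin{itemize}
\item The character $\psi$ is unramified above $v_0$. No Frobenius eigenvalue of $\pi\otimes\psi$ at $w_0^\tau$ is a power of $q_{v_0}$ times one at $w_0$.
\item There is a place $u$ of $F$, split completely in $M$ and unramified for $\pi$, $\xi$ and $M_0$, such that $\psi$ is unramified at one place of $K$ above $u$ and has order greater than $n^2$ on inertia at the other.
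\end{itemize}
Let $\pi'$ be the base change of $\pi_0$ to $MM_0$, twisted by $\psi\xi$. Put
\[
\Theta=\AI_{MM_0}^M(\pi'),\qquad \Pi=\AI_M^E(\Theta).
\]
These are representations of $\GL_n(\A_M)$ and $\GL_{2n}(\A_E)$.

Let $S_0$ be a finite set of finite places of $F$ containing $v_0$, $u$, and all places where any of these data ramify. Make a last base change, linearly disjoint from $MM_0$, in which $v_0$ and $u$ split completely, and after which every place above $S_0$ splits completely in $M$. We keep the same names. Let $\Sigma$ be the set of places of the new $F$ above $v_0$, and $\Sigma_K$ the set of places of the new $K$ above $w_0$. The degree of this base change is $|\Sigma|$, and $r_2$ has been multiplied by it. By the choice of $m$,
\begin{equation}\label{ineq}
|\Sigma|(m^2-1)>nr_2 .
\end{equation}
For $w\in\Sigma_K$, the representation $\Theta_w$ is induced from $m$ copies of one unramified twist of the Steinberg representation of $\GL_2$.

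\begin{proposition}
The representation $\Pi$ is cuspidal and conjugate symplectic, and satisfies \eqref{arch}. We have $\Theta^c\cong\Theta^\vee$ and $\Theta^\tau\not\cong\Theta$. At both places of $M$ above $v\mid\infty$, the exponents of $\Theta$ are $a_{v,1},\dots,a_{v,n}$.
\end{proposition}

\begin{proof}
The exponents of $\Theta$ are $s\pm\nu_v/2+j$, where $j$ runs over the weights of $\xi_0$. They are distinct and lie in $\frac12+\Z$. These exponents and the ramification at $u$ show that no non-trivial element of $\Gal(MM_0/E)$ fixes $\pi'$. This gives cuspidality and $\Theta^\tau\not\cong\Theta$. Conjugate self-duality follows from the choice of $\psi$ and $\xi$.

The function $L(s,\Pi,\OP{As}^-)$ is the product of Asai $L$-functions of $\pi'$ for $MM_0/KM_0$ and $MM_0/K'M_0$, and of Rankin--Selberg $L$-functions of conjugates of $\pi'$. None of these vanishes at $1$ \cite{Sha}. The first is $\zeta_{KM_0}$ times a quadratic twist of the adjoint $L$-function of $\pi$ over $KM_0$, so it has a pole.
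\end{proof}

Define the level $U$ as follows. It is hyperspecial outside $S_0$ and Iwahori at $\Sigma$. At the other places of $S_0$ it is the newform subgroup of $\Pi_v$ \cite{JPSS}. This group need not be neat. We fix a neat normal subgroup obtained by shrinking $U$ at one place above $u$, and always take invariants under the finite quotient. Its order will be prime to $p$.

Let $e_\Sigma$ be the product over $v\in\Sigma$ of the idempotents of the sign character of the finite Iwahori--Hecke algebra. Since $\Pi_v$ is induced from twisted Steinberg representations, the sign character occurs exactly once in its Iwahori invariants. By (A1), each archimedean member $\pi_I=\bigotimes_v\pi_{v,I_v}$ of the packet occurs exactly once among the forms of level $U$ that are fixed by $e_\Sigma$ and have the eigenvalues of $\Pi$.

\subsection{The quadratic twist}
Let $\epsilon$ be the character of $M/E$. Define a quadratic character $\chi$ of the norm one torus of $E/F$ by $\chi(z/z^c)=\epsilon(z)$. It is trivial at the archimedean places and at the places split in $K$, and $\chi\circ\det$ is trivial on $U$.

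Let $J$ be multiplication by the locally constant function $\chi\circ\det$. It is an involution on automorphic forms and on coherent cohomology, and it conjugates $[UgU]$ to $\chi(\det g)[UgU]$. Since $\Pi\otimes\epsilon\cong\Pi$, it preserves the copy of $\pi_I$ just described, and acts on it by a sign $J(I)$.

\begin{proposition}\label{sign}
Let $v$ be a real place of $F$ that splits in $K$. If $I$ and $I'$ agree away from $v$, and $I_v$ and $I'_v$ differ by one element, then $J(I')=-J(I)$.
\end{proposition}

\begin{proof}
We use the discrete part of the trace formula for $G$ twisted by the character $\chi\circ\det$. By \cite{MW} it is a linear combination of the stable discrete trace formulas of the elliptic endoscopic groups $H$ of $(G,\chi\circ\det)$. By the fundamental lemma for spherical functions \cite{LMW}, this identity can be restricted to the terms with the Hecke eigenvalues of $\Pi$.

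Take the test function to be $f_\infty$ times the idempotent given by $U$ and $e_\Sigma$. Proper Levi subgroups do not contribute, because $\Pi$ is cuspidal. So the side of $G$ is
\begin{equation}\label{trace}
\sum_I J(I)\tr\pi_I(f_\infty).
\end{equation}

We now determine which $H$ can contribute. Let $s_H\in\GL_{2n}(\C)$ be the semi-simple element of the endoscopic datum. The Galois action on the eigenspaces of $s_H$ factors through $\Gal(M/F)$, and $\tau$ exchanges the eigenvalues $x$ and $-x$. Ellipticity means that each eigenspace is fixed by $c$ or by $\tau c$. Hence
\[
H=\Res_{K/F}U_{M/K}(n_1)\times\Res_{K'/F}U_{M/K'}(n_2),\qquad n_1+n_2=n .
\]
After restriction to $W_E$, the $L$-embedding twists each factor by a Hecke character and induces from $W_M$.

The stable discrete trace formula of $H$ is a linear combination of the factorizable stable characters attached to its global parameters \cite[Theorem 5.1.2]{M2}. For a parameter that contributes here, the automorphic induction of its twist is $\Pi$. This twist is therefore $\Theta$ or $\Theta^\tau$ \cite{AC}. These are cuspidal, and they are not conjugate self-dual for $M/K'$, because $\Theta^\tau\not\cong\Theta$. Thus $n_1=n$.

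At $v$ the twisting character is trivial, and $H_v$ is the ordinary endoscopic group $U(n)\times U(n)$ of $G_v$. Both $\Theta$ and $\Theta^\tau$ give the same discrete parameter of $H_v$. In it, each factor accounts for one copy of each exponent $a_{v,i}$. By Shelstad's character identities \cite{She}, the transfer of its stable character is a multiple of
\[
\sum_{I_v}\langle s_H,\pi_{v,I_v}\rangle\tr\pi_{v,I_v}.
\]
Reflecting the chamber in the noncompact simple root $\alpha_i$ multiplies the coefficient by $\alpha_i^\vee(s_H)$. This is $-1$, since the two copies of $a_{v,i}$ lie in opposite eigenspaces of $s_H$.

So \eqref{trace}, as a function of $f_v$, is a multiple of $\sum(-1)^{|I_v|}\tr\pi_{v,I_v}(f_v)$. The result follows by linear independence of characters.
\end{proof}

\begin{corollary}\label{charzero}
The $\Pi$-part of $e_\Sigma H^i(X_U,\cE_0)\otimes\C$ is zero for $i>t$ and one-dimensional for $i=t$. In degree $t-1$, the subspace on which $J$ has the same sign as in degree $t$ has dimension at most $nr_2$.
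\end{corollary}

\begin{proof}
By (A2) and (S1), degree $t-1$ has one line for each pair $(v,i)$. By proposition \ref{sign}, only the $r_2$ places $v$ that do not split in $K$ can give the same sign.
\end{proof}

\section{Deformations}

Let $\mathcal O$ be the ring of integers of a sufficiently large $p$-adic field, with residue field $\FF$. In this section $p$ splits in $k$, the image of $\bar\rho_p$ contains a conjugate of $\SL_2(\FF_p)$, and \emph{$p$ is sufficiently large in terms of the data of section 4}.

Let $\sigma$ be the representation of $G_M$ induced from the $p$-adic character attached to the algebraic Hecke character $\psi\xi|\cdot|^{1-n-s}$ of $MM_0$. Put
\[
r=\rho_p|_{G_M}\otimes\sigma,\qquad R=\Ind_M^E r .
\]
Then $R$ corresponds to $\Pi\otimes|\det|^{1/2-n}$, and $r^c\cong r^\vee(1-2n)$. Let $S$ be the set of places of $K$ above $S_0$ or $p$. All of them split in $M$.

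\subsection{Taylor--Wiles primes}
The proof of the next lemma shows that $\bar r$ is absolutely irreducible. It therefore extends to a homomorphism from $G_K$ to the group $\mathcal G_n$ of \cite[section 2.1]{CHT}, and $G_K$ acts on $\ad\bar r$. The ramification at $u$ gives $\bar r\not\cong\bar r^\tau$, so $\bar R$ is absolutely irreducible too.

\begin{lemma}\label{TW}
There is an integer $q$ such that, for every $j\geq1$, there is a set $Q$ of $q$ places of $F$, away from $S_0$ and $p$, with the following properties.
\begin{enumerate}
\item Each $v\in Q$ splits completely in $M$, we have $q_v\equiv1\bmod p^j$, and Frobenius at $v$ has distinct eigenvalues on $\bar R$.
\item No nonzero class in $H^1(G_{K,S},\ad\bar r(1))$ is trivial at all places above $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $M_j=M(\zeta_{p^j})$ and $H=\bar\sigma(G_{M_j})$. Let $H_0\subset H$ be the diagonal subgroup, of index $m$.

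The ratio $\beta$ of two diagonal characters of $\sigma$ has infinite order and satisfies $\beta\beta^c=1$. If $\bar\beta^a$ is trivial on $G_{M_jM_0}$, then it is $c$-invariant, so $\bar\beta^{2a}=1$. For large $p$ this forces $a>m^2$. Hence $H_0$ contains an element with distinct eigenvalues. Every element of $H\setminus H_0$ also has distinct eigenvalues.

The algebras $\FF[h]$ generated by these elements span the full matrix algebra. So $H$ is absolutely irreducible. Using the trace pairing, every nonzero $H$-submodule $V\subset\ad\bar\sigma$ has $V^h\neq0$ for some such $h$.

Let $L_j/M_j$ be the extension cut out by $\bar\rho_p,\bar\rho_p^\tau,\bar\sigma,\bar\sigma^\tau$. Put $\Gamma=\Gal(L_j/M)$, and let $\Gamma'$ be the last term of its derived series. By Dickson's theorem, $\bar\rho_p$ and $\bar\rho_p^\tau$ each map $\Gamma'$ onto a group $\SL_2(\FF_{p^f})$, and $\Gal(L_j/M_j)/\Gamma'$ has order prime to $p$.

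The kernel of $\bar\rho_p$ on $\Gamma'$ is perfect or has order at most $2$. For $p\geq7$ the group $\SL_2(\FF_{p^f})$ has no $H^1$ with coefficients in $\ad\bar\rho_p$. So $H^1(\Gamma',\ad\bar r)=0$, and
\[
H^1(\Gamma,\ad\bar r(1))=H^1(\Gal(M_j/M),\FF(1))=0 .
\]

Let $\kappa$ be a cocycle representing a nonzero class in (2). By the above, $\kappa(G_{L_j})$ spans a nonzero submodule $W$ of $\ad\bar\rho_p\otimes\ad\bar\sigma$. It contains $\FF\otimes V$ or $\ad^0\bar\rho_p\otimes V$ for some nonzero $H$-submodule $V$. Choose $g\in G_{M_j}$ such that $\bar\sigma(g)$ has distinct eigenvalues and $V^g\neq0$.

Multiply $g$ by an element of $\Gamma'$ so that $\bar r(g)$ and $\bar r^\tau(g)$ each have distinct eigenvalues. This excludes only a proportion $O(m^2/p)$ of $\Gamma'$. Then multiply by an element of inertia at $u$, so that they have no eigenvalue in common. We still have $W^g\neq0$, so $W\not\subset(g-1)\ad\bar r$.

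After multiplying $g$ by an element of $G_{L_j}$, we get $\kappa(g)\notin(g-1)\ad\bar r$. By Cebotarev density there are infinitely many $v$ as in (1) above which $\kappa$ is non-trivial. So $q=\dim H^1(G_{K,S},\ad\bar r(1))$ suffices.
\end{proof}

For $w\in S$ let $R_w$ be the lifting ring of $\bar r$ at $w$. Let $R_Q$ be the universal ring for $\mathcal G_n$-valued deformations of $\bar r$, with fixed multiplier, unramified outside $S$ and $Q$. Adding framings at $S$ gives $R_Q[[z]]$, where $z$ stands for $n^2|S|$ variables.

\begin{corollary}\label{present}
The ring $R_Q[[z]]$ is topologically generated over $\widehat\bigotimes_{w\in S}R_w$ by
\[
g_0=2nq-r_1\,n(n-1)/2-r_2\,n^2
\]
elements.
\end{corollary}

\begin{proof}
By the Greenberg--Wiles formula and lemma \ref{TW}(2), the relative tangent space has dimension at most
\[
\sum_{w\mid Q}\big(h^1(K_w,\ad\bar r)-h^0(K_w,\ad\bar r)\big)-\sum_{w\mid\infty}h^0(K_w,\ad\bar r);
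\]
compare \cite[section 2.3]{CHT}. Each of the $2q$ terms of the first sum is $n$. In the second sum, a complex place gives $n^2$ and a real place gives $n(n\pm1)/2$.
\end{proof}

\subsection{Cohomology modulo $p$}
Let $U_0(Q)\subset U$ have Iwahori level at $Q$. Let $U_1(Q)$ be the kernel of the map
\[
U_0(Q)\to\Delta_Q=(\Z/p^j)^{2nq}
\]
given by the diagonal entries.

For $v\in\Sigma\cup Q$ the local Hecke algebra has commuting characters $t_{v,1},\dots,t_{v,2n}$ of $W_{F_v}$. The polynomials $P_{v,g}(X)=\prod_i(X-t_{v,i}(g))$ have central coefficients, and they give the characteristic polynomials of the local parameter \cite[section 2.2]{ACC}. For $v\in Q$, the values of the $t_{v,i}$ on inertia give the action of $\Delta_Q$.

Let $\mathbb T$ be the $\mathcal O$-algebra generated by these coefficients and by the spherical operators away from $S_0$, $Q$ and $p$. For each $v\in Q$, order the Frobenius eigenvalues of $\bar R$. A subscript ``loc'' means localization at the maximal ideal of $\mathbb T$ defined by $\Pi$, and at these values of the $t_{v,i}$ on a Frobenius lift.

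Modulo $p$, the Iwahori--Hecke algebra at $v\in Q$ is $\FF[\Z^{2n}\rtimes S_{2n}]$. Since $p>2n$ and the eigenvalues are distinct, the localized cohomology of level $U_0(Q)$ is isomorphic to that of level $U$.

The groups $U_0(Q)$ and $U_1(Q)$ have the same unipotent elements. So $X_{U_1(Q)}\to X_{U_0(Q)}$ is an \'etale $\Delta_Q$-cover for a common cone decomposition. We obtain a spectral sequence
\begin{equation}\label{ss}
\OP{Tor}_i^{\FF[\Delta_Q]}\big(H^b(X_{U_1(Q),\FF},\cE_a)_{\rm loc},\FF\big)
\Rightarrow H^{b-i}(X_{U,\FF},\cE_a)_{\rm loc}.
\end{equation}
It commutes with $J$ and with the Hecke algebras at $\Sigma$. If the abutment vanishes above some degree, then so does the cohomology of level $U_1(Q)$, by Nakayama's lemma.

Put
\[
H_Q=e_\Sigma H^t(X_{U_1(Q),\FF},\cE_0)_{\rm loc},
\]
and let $T_Q$ be the image of $\mathbb T$ in $\OP{End}(H_Q)$.

Fix a Frobenius lift $g$ at $v\in\Sigma$. Let $x,y\in\FF$ be its two eigenvalues on $\bar r$ at the place of $\Sigma_K$ above $v$. Each has multiplicity $m$, and $y/x=q_v^{\pm1}$. For large $p$, no other eigenvalue on $\bar R$ equals $x$, $y$ or $q_v^{\pm1}y$. By Hensel's lemma, $P_{v,g}$ has monic factors $P_x,P_y$ over $T_Q$ that lift $(X-x)^m$ and $(X-y)^m$. Let $D_v$ be the resultant of $P_x(xX)$ and $P_y(yX)$.

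\begin{proposition}\label{cyclic}
The module $H_Q$ is free of rank one over $T_Q$. The ring $T_Q$ is the quotient of $\FF[\Delta_Q]$ by a proper ideal with at most $nr_2$ generators. The involution $J$ acts on $H_Q$ by a sign, and $D_v=0$ in $T_Q$ for all $v\in\Sigma$.
\end{proposition}

\begin{proof}
The cohomology of $\cE_0$ at the fixed level $U$ is finitely generated over a localization of a ring of integers. For large $p$ it has no $p$-torsion, and no other system of eigenvalues in it is congruent to that of $\Pi$. So corollary \ref{charzero} also holds for $e_\Sigma H^*(X_{U,\FF},\cE_0)_{\rm loc}$.

By \eqref{ss}, the coinvariants of $H_Q$ are one-dimensional. Hence $H_Q\cong\FF[\Delta_Q]/\mathfrak b$ for a proper ideal $\mathfrak b$. The involution $J$ is $\FF[\Delta_Q]$-linear, so it acts on this cyclic module by a sign.

By \eqref{ss} again, $\OP{Tor}_1(H_Q,\FF)$ is a quotient of the $e_\Sigma$-part of the abutment in degree $t-1$. On it $J$ acts by the same sign as in degree $t$. Its dimension, which is the number of generators of $\mathfrak b$, is therefore at most $nr_2$.

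We have $T_Q\subset\FF[\Delta_Q]/\mathfrak b$. For a Frobenius lift $g$ at $v\in Q$, the roots $t_{v,i}(g)$ of $P_{v,g}$ are residually distinct, so they lie in $T_Q$. As $g$ varies, their ratios generate the image of $\Delta_Q$. So equality holds.

It remains to treat $D_v$. Write $X_i=t_{v,i}(g)$. The weights of $(X_1,\dots,X_{2n})$ on the Iwahori invariants of $\Pi_v$ are shuffles of the weights of the inducing representations. Each Steinberg factor has a single weight. Label $x$ and $y$ so that this weight reduces to $(x,y)$. Then no weight begins with $y$. By \eqref{ss}, the same is true for $H^t(X_{U_1(Q),\FF},\cE_0)_{\rm loc}$.

The Iwahori--Hecke algebra contains the usual intertwiners $\varphi_i$. They interchange $X_i$ and $X_{i+1}$, and satisfy
\[
\varphi_i^2=\pm(X_i-q_vX_{i+1})(X_{i+1}-q_vX_i).
\]
Consider a generalized weight space, and an index $i$ at which the weight is $y$. The operator $\varphi_1\cdots\varphi_{i-1}$ is zero on this space, since it moves $y$ to the front. Composing with $\varphi_{i-1}\cdots\varphi_1$, we see that the space is killed by
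\[
\prod_{h<i}(X_h-q_vX_i)(X_i-q_vX_h).
\]
Up to a unit, this is the product of $X_h/x-X_i/y$ over the indices $h<i$ of weight $x$. That product divides $D_v$.
\end{proof}

\subsection{Galois representations over $T_Q$}
Let $\Lambda$ be a finite set of Hodge--Tate types, and let $w\mid p$ be a place of $M$. In the lifting ring of $\bar R|_{G_{M_w}}$, let $\mathfrak a_w(\Lambda)$ be the intersection of the ideals of the crystalline special fibres with types in $\Lambda$.

\begin{proposition}\label{galois}
There are an integer $e$ and a finite set $\Lambda$, independent of $j$ and $Q$, with the following property. There are an ideal $I_Q\subset T_Q$ with $I_Q^e=0$ and a surjection $R_Q\to T_Q/I_Q$ whose deformation $r_Q$ satisfies:
\begin{enumerate}
\item for $v\in\Sigma$ and $g\in W_{F_v}$, the characteristic polynomial of $g$ on $r_Q\oplus r_Q^\tau$ is $P_{v,g}$;
\item for $w\mid p$, the lifting $(r_Q\oplus r_Q^\tau)|_{G_{M_w}}$ kills $\mathfrak a_w(\Lambda)$.
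\end{enumerate}
\end{proposition}

\begin{proof}
Consider finite localized $\mathbb T\otimes\FF$-modules. Call such a module \emph{$(e,\Lambda)$-good} if the image of $\mathbb T$ in its endomorphism ring, modulo an ideal whose $e$-th power is zero, carries a lifting $R'$ of $\bar R$ with these properties:
\begin{itemize}
\item it is unramified outside $S_0$, $Q$ and $p$, and $R'^c\cong R'^\vee(1-2n)$;
\item its characteristic polynomials are the Hecke polynomials at split unramified places, and are the $P_{v,g}$ at $\Sigma\cup Q$;
\item it kills every $\mathfrak a_w(\Lambda)$.
\end{itemize}
Subquotients of a good module are good. An extension of an $(e,\Lambda)$-good module by an $(e',\Lambda')$-good module is $(e+e',\Lambda\cup\Lambda')$-good. Indeed, the two liftings glue over the image of $\mathbb T$ in the product of the two rings, by Carayol's theorem, because $\bar R$ is absolutely irreducible.

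We follow the argument of \cite{Bo,GK}, keeping track of uniformity in $Q$. Choose $a_0$ such that (S2) and (S4) hold at level $U$ for $a\geq a_0$. By \eqref{ss}, the localized higher cohomology of $\cE_a$ at level $U_1(Q)$ then vanishes for every $Q$. So its localized $H^0$ lifts to characteristic zero. The image of $\mathbb T$ there is reduced and flat over $\mathcal O$. By (S4) this $H^0$ is good, with $e=1$ and one Hodge--Tate type depending only on $a$.

By (S3) there are exact sequences
\[
0\to\cE_a|_{Z_i}\to\cE_{a+b_i}|_{Z_i}\to\cE_{a+b_i}|_{Z_{i+1}}\to0 .
\]
For $a\geq a_0+\sum b_i$ they show that $H^*(Z_i,\cE_a)_{\rm loc}$ is a quotient of $H^0(Z_0,\cE_a)_{\rm loc}$, and so is good. For smaller $a$ they express $H^*(Z_i,\cE_a)_{\rm loc}$ as an extension of subquotients of such groups with larger $a$. After a number of steps independent of $Q$, we find that $H^*(Z_0,\cE_0)_{\rm loc}$ is good. Hence $H_Q$ is $(e,\Lambda)$-good for some $e$ and $\Lambda$ independent of $Q$.

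Let $R'$ be the resulting lifting over $T_Q/I_Q$. Let $v$ be an unramified place that splits in $E$ and is inert in $K$. The Hecke operator that gives the trace of Frobenius at $v$ anticommutes with $J$. Since $J$ is a scalar on $H_Q$, this operator is zero in $T_Q$. By Cebotarev density, $\tr R'$ vanishes outside $G_M$.

Thus $R'\cong R'\otimes\epsilon$, and so $R'=\Ind_M^Er_Q$ for a lifting $r_Q$ of $\bar r$. Since $\bar r\not\cong\bar r^\tau$, the polarization of $R'$ restricts to one of $r_Q$. This gives a map $R_Q\to T_Q/I_Q$.

The image of this map contains the coefficients of $P_{v,g}$ for $v\in Q$. As in the proof of proposition \ref{cyclic}, it contains the image of $\Delta_Q$. So the map is surjective.
\end{proof}

\section{Main Theorems}

\subsection{A singular lifting ring}

\begin{lemma}\label{local}
Let $w\in\Sigma_K$, with $p\nmid q_w(q_w^2-1)$, and suppose that $\bar r$ is unramified at $w$. Then $R_w$ has $m+1$ irreducible components $C_0,\dots,C_m$. With their reduced structures they are geometrically integral of dimension $n^2$, and:
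\begin{enumerate}
\item the resultant $D_v$, formed from the universal lifting, is not identically zero on $C_0$;
\item for $i\geq1$, the embedding dimension of $C_i$ is at least $n^2+m^2-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The residual Frobenius is $\OP{diag}(x1_m,y1_m)$. After splitting off $2m^2$ free variables, we may write the universal Frobenius as
\[
\Phi=\OP{diag}\big(x(1+A),\,y(1+B)\big).
\]
A generator of tame inertia acts by a matrix $1+N$ with $\Phi^{-1}(1+N)\Phi=(1+N)^{q_w}$. Order the blocks so that $y=q_wx$, and let $Y$ be the upper right block of $N$.

Let $\mathfrak c$ be the ideal generated by the entries of the other three blocks, and let $\mathfrak m$ be the maximal ideal. Modulo $\mathfrak{mc}$ we have $N^2=0$, and so $\Phi^{-1}N\Phi=q_wN$. On those three blocks, conjugation by the residual Frobenius has eigenvalues $1,1,q_w^{-1}$, none of which is $q_w$. So $\mathfrak c=\mathfrak{mc}$, and $\mathfrak c=0$. The remaining equation is
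\[
AY=YB .
\]

This defines a cone in affine space of dimension $3m^2$. The matrices $Y$ of rank $i$ form an irreducible variety of dimension $i(2m-i)$. For each such $Y$, the equation imposes $i(2m-i)$ independent linear conditions on $(A,B)$. So the components of the cone are the closures of the loci where $Y$ has rank $i$, and each has dimension $2m^2$.

Each component is itself a cone. Its completion at the origin is therefore integral, and its tangent space there is its linear span.

For $i=0$ the matrices $A$ and $B$ are arbitrary, which gives (1). Let $i\geq1$. The span contains $(0,0,Y)$ for every $Y$ of rank $i$, and hence for all $Y$. Taking $Y=\OP{diag}(1_i,0)$, we see that it contains $(E_{11},E_{11},0)$, where $E_{11}$ is the first matrix unit. It is also stable under independent conjugation of $A$ and $B$. Differences of idempotents of rank one span the matrices of trace zero. So the span has dimension at least $3m^2-1$, which gives (2).
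\end{proof}

\subsection{Proof of main theorems}

\begin{theorem}\label{precise}
Let $\pi$ be of cohomological type and special at $w_0$. Let $k\not\subset K$ be an imaginary quadratic field in which the residue characteristic of $w_0$ is inert. There is a constant $p_0$ with the following property. If $p>p_0$ splits in $k$ and the image of $\bar\rho_p$ contains a conjugate of $\SL_2(\FF_p)$, then the image of inertia at $w_0$ under $\bar\rho_p$ has order divisible by $p$.
\end{theorem}

\begin{proof}
Carry out the constructions of section 4, which do not depend on $p$. For large $p$ the hypothesis on the image survives the base changes. Suppose that the conclusion fails. After base change, inertia at each $w\in\Sigma_K$ acts on $\bar\rho_p$ unipotently, by theorem \ref{main}(1), and through a group of order prime to $p$. So $\bar r$ is unramified at $\Sigma_K$.

For each $j$ choose $Q_j$ as in lemma \ref{TW}. Put $\mathcal S=\FF[[y_1,\dots,y_{2nq}]]$, so that $\FF[\Delta_{Q_j}]=\mathcal S/(y_1^{p^j},\dots,y_{2nq}^{p^j})$. By proposition \ref{cyclic}, $T_{Q_j}$ is the quotient of this ring by $nr_2$ elements $f_{j,i}$ of the maximal ideal of $\mathcal S$.

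Write $T_{Q_j}/I_{Q_j}=\mathcal S/\mathfrak d_j$. Corollary \ref{present} and proposition \ref{galois} give surjections
\[
\Big(\widehat\bigotimes_{w\in S}R_w\Big)[[x_1,\dots,x_{g_0}]]\to(\mathcal S/\mathfrak d_j)[[z]].
\]
Pass to a subsequence along which the $f_{j,i}$, the ideals $\mathfrak d_j$, these surjections, and the local liftings in proposition \ref{galois}(2) all stabilize modulo every power of the maximal ideal. This is possible because $\FF$ is finite.

In the limit we get elements $f_1,\dots,f_{nr_2}$ and an ideal $\mathfrak d$ with $\mathfrak d^e\subset(f_1,\dots,f_{nr_2})$. Hence $\dim\mathcal S/\mathfrak d\geq2nq-nr_2$. Let $A$ be an integral quotient of $(\mathcal S/\mathfrak d)[[z]]$ of maximal dimension. With
\[
d_0=2nq+n^2|S|-nr_2,
\]
we have
\begin{equation}\label{bounds}
\dim A\geq d_0,\qquad \OP{embdim}A\leq d_0+nr_2 .
\end{equation}

Since $A$ is a domain, each local lifting in proposition \ref{galois}(2) factors over $A$ through a single crystalline special fibre. By lemma \ref{alg}, $A$ is a quotient of
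\[
R_\infty=\Big(\widehat\bigotimes_{w\in S,\ w\nmid p}R_w\ \widehat\otimes\ \widehat\bigotimes_{w\mid p}R_w^{\rm alg}\Big)[[x_1,\dots,x_{g_0}]].
\]
Moreover
\[
\dim R_\infty\leq n^2|S|+(r_1+2r_2)\frac{n(n-1)}2+g_0=d_0 .
\]
So $\OP{Spec}A$ is an irreducible component of $\OP{Spec}R_\infty$, and has dimension $d_0$.

Extend scalars to $\overline\FF_p$ and replace $A$ by a reduced irreducible component. This preserves \eqref{bounds}. Over an algebraically closed field, a completed tensor product of complete local domains is a domain. So $A$ is a power series ring over the completed tensor product of one component of each local factor.

For $w\in\Sigma_K$ the resultant $D_v$ vanishes in $A$, by propositions \ref{cyclic} and \ref{galois}(1). By lemma \ref{local}(1), the component chosen at $w$ is not $C_0$. Dimension and embedding dimension are both additive in completed tensor products. Lemma \ref{local}(2) therefore gives
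\[
\OP{embdim}A\geq d_0+|\Sigma|(m^2-1).
\]
Together with \eqref{bounds}, this contradicts \eqref{ineq}.
\end{proof}

\noindent\emph{Proof of theorem \ref{residual}.}
There are infinitely many fields $k$ as in theorem \ref{precise}. The primes that split in none of $h$ independent such fields have density $2^{-h}$. By lemma \ref{big} and theorem \ref{precise}, the exceptional primes have upper density at most $2^{-h}$ for every $h$. \qed

\medskip
\noindent\emph{Proof of theorem \ref{main}(2).}
Suppose that $\pi_w$ is not special. Since $\pi_w$ is generic, $\phi_w(\pi)$ is not a sum of two characters with ratio $|\cdot|$. It therefore admits no nonzero monodromy operator, and (2) follows from (1).

There are only finitely many places at which $\pi_w$ is special. At such a place it suffices, by (1), to show that the monodromy operator of $\rho_p$ is nonzero. If it were zero, inertia would act through a finite group whose order is independent of $p$. Theorem \ref{residual} rules this out for a set of primes of density one. \qed

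\end{document}
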